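# Spaces of tight contact structures on 3-manifolds with a circle action

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the space of tight contact structures on the 3-torus: every component is a circle. The identity component of the contactomorphism group is therefore homotopy equivalent to $T^2$, as Giroux predicted. This is one case of an $h$-principle for Seifert manifolds. If a circle-invariant contact structure has Legendrian orbits, and these lie over essential curves, then every family in its isotopy class can be made invariant. Over any base other than the torus, the isotopy class is contractible. The proof takes the method by which Fernández and Muñoz-Echániz cut families of contact structures along spheres, and extends it to tori and annuli, whose dividing sets jump in families.

## 1 Introduction

Manifolds are oriented, and contact structures are positive and co-oriented. Homotopy equivalences and contractibility are meant in the weak sense.

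### 1.1 Main result

Write $\mathcal C(Y,\xi)$ for the space of contact structures isotopic to $\xi$ on a closed connected 3-manifold $Y$. Write $\mathrm{Cont}_0(Y,\xi)$ for the group of contactomorphisms that are *smoothly* isotopic to the identity.

By Giroux [G2] and Kanda [K], every tight contact structure on $T^3=\mathbb R^3/\mathbb Z^3$ is diffeomorphic to one of
$$\xi_n=\ker\big(\cos(2\pi nx)\,d\theta-\sin(2\pi nx)\,dy\big),\qquad n\ge 1 .$$
The fundamental group of $\mathcal C(T^3,\xi_n)$ was studied in [GG, B, GK] and is infinite cyclic. Those works leave the higher homotopy groups open.

**Question 1.1.** What are the homotopy types of $\mathcal C(T^3,\xi_n)$ and $\mathrm{Cont}_0(T^3,\xi_n)$?

We give a complete answer.

**Theorem 1.1.** *Let $n\geq 1$.*

*(A) The circle of translates of $\xi_n$ includes into $\mathcal C(T^3,\xi_n)$ as a homotopy equivalence.*

*(B) The group $T^2\times\mathbb Z/n$ of translations preserving $\xi_n$ includes into $\mathrm{Cont}_0(T^3,\xi_n)$ as a homotopy equivalence.*

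**Remark 1.1.** The manifold $(T^3,\xi_1)$ is the bundle of co-oriented contact elements of $T^2$. By (B), the lift $\mathrm{Diff}(T^2)\to\mathrm{Cont}(T^3,\xi_1)$ is a homotopy equivalence on identity components. This is the genus one case of a conjecture of Giroux [G4]. The conjecture was proved for surfaces with non-empty boundary in [FMP].

Theorem 1.1 comes from a more general statement. Let $Y$ carry an effective circle action without fixed points, and let $\pi:Y\to\Sigma$ be the projection to the orbit space. This is an oriented 2-orbifold with cone points.

For an invariant contact structure $\xi$, the Legendrian orbits project to a multicurve $\Gamma\subset\Sigma$. Each region of $\Sigma\setminus\Gamma$ has a sign, according to whether its orbits are positively or negatively transverse to $\xi$. Call $\Gamma$ *essential* if it is non-empty and no component bounds a disk containing at most one cone point.

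**Theorem 1.2.** *Let $\xi$ be an invariant contact structure on $Y$ whose multicurve $\Gamma$ is essential. Then the subspace of invariant contact structures in $\mathcal C(Y,\xi)$ includes as a homotopy equivalence.*

*Consequently $\mathcal C(Y,\xi)$ has the homotopy type of the space of signed multicurves isotopic to $\Gamma$. It is a circle if $\Sigma$ is a torus without cone points, and it is contractible otherwise.*

**Corollary 1.1.** *Let $(Y,\xi)$ be as in Theorem 1.2.*

*(A) Unless $\Sigma$ is a torus without cone points, the action $S^1\to\mathrm{Cont}_0(Y,\xi)$ is a homotopy equivalence. In particular, the contact mapping class group injects into the smooth one.*

*(B) If $Y$ is a non-trivial circle bundle over the torus, then $\mathrm{Cont}_0(Y,\xi)\simeq S^1\times\mathbb Z$.*

**Remark 1.2.** Some hypothesis on $\Gamma$ is needed. The invariant tight structures on $S^1\times S^2$ form a space equivalent to $S^2$. The space of all tight structures is equivalent to the free loop space of $S^2$ [FMP]. We do not treat the case $\Gamma=\emptyset$, nor Legendrian circle bundles over surfaces of higher genus.

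### 1.2 Examples

**Example 1.1.** On a circle bundle over a closed surface of positive genus, every essential signed multicurve occurs [L]. Up to isotopy, the resulting structures are all the universally tight ones that have a Legendrian fibre of twisting number zero [G3, H2].

**Example 1.2.** Let $\Sigma$ have genus two, and let $\Gamma$ be an odd number $m\ge3$ of parallel copies of a separating essential curve. The corresponding structure on $\Sigma\times S^1$ has zero Euler class and positive Giroux torsion. Its contact invariant therefore vanishes [GHV].

### 1.3 Dehn twists on connected sums

Fernández and Muñoz-Echániz [FME] proved that the contact Dehn twist $\tau$ on the neck of a connected sum has infinite order, under a hypothesis on the contact invariants of the summands. For the summands above we can compute the whole group of smoothly trivial contact mapping classes, without Floer theory.

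**Corollary 1.2.** *Let $(Y_\pm,\xi_\pm)$ be as in Corollary 1.1(A). Then $\pi_0\mathrm{Cont}_0(Y_-\#Y_+,\xi_-\#\xi_+)$ is infinite cyclic, generated by $\tau^2$.*

This applies to Example 1.2, where the hypothesis of [FME] fails.

### 1.4 Context

**1.4.1 Known homotopy types.** The basic result is the theorem of Eliashberg and Mishachev for the ball and the sphere [EM]. Fernández, Martínez-Aguinaga and Presas [FMP] used it to treat $S^1\times S^2$, standard handlebodies, and Legendrian circle bundles with boundary. Fernández and Min [FM] treated Legendrian Seifert fibrations with boundary. Fernández [F] proved a complete $h$-principle for a class of overtwisted structures.

**1.4.2 Low degrees.** Lutz [L] classified invariant contact structures on circle bundles up to equivariant isotopy. For circle bundles, the $\pi_0$ part of Theorem 1.2 is due to Giroux [G3] and Honda [H2], and we cut along the same kinds of surfaces as they do.

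Geiges and Gonzalo [GG] and Bourgeois [B] found an element of infinite order in $\pi_1\mathcal C(T^3,\xi_n)$. Geiges and Klukas [GK] computed this group; see also Giroux and Massot [GM].

**1.4.3 Cutting families.** Our starting point is the parametric version of Colin's decomposition theorem in [FME], which builds on [FMP]. There, an entire family of tight structures is deformed until a fixed sphere is convex and standard for every member. The family is then cut along that sphere. This is possible because a convex sphere in a tight manifold has only one possible dividing set.

A convex torus can have arbitrarily many dividing curves, so we use several parallel copies of it. This is a many-parameter form of the isotopy discretisation of Colin and Honda [C, H3].

### 1.5 Sketch of the proof of Theorem 1.2

Take a torus that is a union of orbits, together with a sequence of parallel copies of it. A $d$-parameter family of contact structures can be perturbed so that, for each parameter, one of $d+1$ given copies is convex. Up to homotopy, $\mathcal C(Y,\xi)$ is therefore covered by the open sets on which a given copy is convex. It is enough to prove the theorem on the finite intersections of these sets.

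We choose the torus so that its dividing curves must be parallel to the orbits. Their number is not controlled. This does no harm, because each number that occurs is also realised by an invariant germ. So on each intersection we can make the family invariant near the convex copies and cut along them.

We repeat this with annuli until only solid tori are left. On a solid torus, the dividing set of a meridian disk cannot change, and the theorem of Eliashberg and Mishachev finishes the proof.

### 1.6 Outline

Section 2 collects the results we quote. Section 3 treats families of convex surfaces. Section 4 deals with the first torus and with the final solid tori. Section 5 proves Theorem 1.2, and Section 6 deduces the other statements.

## 2 Background

This section fixes conventions and recalls the theory of invariant contact structures.

### 2.1 Notation and standard tools

Some of our spaces consist of objects that agree with a given germ near a closed set. They carry the direct limit topology over neighbourhoods of that set. A compact family thus agrees with the germ on a single neighbourhood.

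An inclusion $A\subset X$ is a homotopy equivalence if and only if every map $(D^d,\partial D^d)\to(X,A)$, $d\ge0$, is homotopic as a map of pairs to a map into $A$. The latter map can then be taken constant.

**Lemma 2.1** ([Mc, Theorem 6]). *Let $A\subset X$ and let $\{U_i\}$ be an open cover of $X$. Put $U_I=\bigcap_{i\in I}U_i$. If $A\cap U_I\to U_I$ is a homotopy equivalence for every finite non-empty $I$, then so is $A\to X$.*

**Theorem 2.1** ([E, EM]). *Let $(B,\xi)$ be a tight 3-ball with convex boundary. The space of tight contact structures on $B$ that equal $\xi$ near $\partial B$ is contractible.*

A *multicurve* on a compact oriented 2-orbifold is a compact properly embedded 1-manifold missing the cone points, with alternating signs on the complementary regions. Multicurves are always fixed near the boundary. We use the following standard consequence of [Gr].

**Lemma 2.2.** *Suppose that no component of a non-empty multicurve bounds a disk free of cone points. Then the space of multicurves isotopic to it is contractible, except on a torus without cone points. There it is homotopy equivalent to the circle of translates of an equally spaced linear multicurve.*

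### 2.2 Invariant contact structures

Let $\partial_\theta$ generate the circle action. An invariant contact structure has an invariant contact form $\alpha$. The function $u=\alpha(\partial_\theta)$ descends to the base. Locally $\alpha=\lambda+u\,d\theta$ for a 1-form $\lambda$ on the base, and the contact condition is
$$u\,d\lambda+\lambda\wedge du>0. \tag{1}$$
So $0$ is a regular value of $u$, and $\Gamma=u^{-1}(0)$. Since $du$ vanishes at cone points, $\Gamma$ avoids them.

**Lemma 2.3** (after Lutz [L]). *Let the base be compact, with an invariant germ fixed near the boundary if there is one. Then $\xi\mapsto\Gamma$ is a homotopy equivalence from the space of invariant contact structures onto a union of components of the space of multicurves.*

*Proof.* We may replace structures by forms and multicurves by defining functions $u$, since both choices are convex. For fixed $u$, condition (1) is open and convex in $\alpha$.

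Let $\omega$ be a connection form. Then $u'\mapsto\alpha+(u'-u)\omega$ is a local section of $\alpha\mapsto u$. Partitions of unity and linear interpolation show that this map is a homotopy equivalence onto its image. The image is a union of components, because we can rescale $\alpha$ and lift isotopies of the base horizontally. $\square$

We also need three facts from [L, G1, G3].

* **(I1)** Let $P$ be a compact connected surface. Fix an invariant contact germ near $\partial P\times S^1$ whose multicurve is transverse to $\partial P$. Every non-empty multicurve on $P$ extending that of the germ is realised by an invariant contact structure on $P\times S^1$ extending the germ.
* **(I2)** An invariant contact structure on $S^2\times S^1$ is tight if and only if $\Gamma$ is connected.
* **(I3)** On a circle bundle over a closed surface, an invariant contact structure is universally tight if no component of $\Gamma$ bounds a disk.

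In Theorem 1.2, each component of $\Gamma$ has infinite order in the orbifold fundamental group. Hence $\Sigma$ is Euclidean or hyperbolic, $Y$ is aspherical and Haken, and the orbits are $\pi_1$-injective. Applying (I3) over a finite manifold cover of $\Sigma$ shows that $\xi$ is universally tight.

## 3 Families of convex surfaces

In this section we show how to make surfaces convex in families, and how to normalise the contact structures near them.

### 3.1 Slabs

A *slab* is an embedded product $F\times[-1,1]$, with last coordinate $z$, of one of three kinds. The contact structures under consideration are required to equal $\ker(\beta_0+w_0\,dz)$ near $\partial F\times[-1,1]$.

1. $F$ is a torus with coordinates $(s,\theta)$.
2. $F=[0,1]\times S^1$ with coordinates $(s,\theta)$. Here $w_0=1$, with $\beta_0=s\,d\theta$ near $s=0$ and $\beta_0=(s-1)\,d\theta$ near $s=1$.
3. $F$ is a disk with polar coordinates $(r,\varphi)$. Here $\beta_0=-\sin(N\varphi)\,dr$ and $w_0=\cos(N\varphi)$, for some $N\ge1$.

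In each case $\partial F$ is Legendrian. In the first two cases the circle acts by translating $\theta$. We call a closed curve *vertical* if it is isotopic to an orbit.

A *convex pair* on $F$ consists of a 1-form $\beta$ and a function $w$, equal to $(\beta_0,w_0)$ near $\partial F$, such that
$$w\,d\beta+\beta\wedge dw>0. \tag{2}$$
Equivalently, $\beta+w\,dz$ is a contact form on $F\times\mathbb R$.

A level $F\times\{z\}$ is *convex* for a contact structure if some defining form restricts on it to the first entry of a convex pair. Its *dividing set* is $w^{-1}(0)$. This is well defined up to isotopy, because (2) is convex in $w$.

Convexity is an open condition on the contact structure. It can be achieved by a small isotopy supported near the level and away from its boundary. In a tight manifold, the dividing set of a convex level has no contractible closed component (Giroux's criterion). For these two facts see [G1, G3] and [H1, Proposition 3.1 and Theorem 3.5].

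Suppose $\beta=u(s)\,d\theta+b(s)\,ds$ is invariant. By averaging, we may look for an invariant $w$, and (2) becomes
$$wu'-uw'>0. \tag{3}$$
This has a solution exactly when $u$ has zeros and all of them are simple. To construct one, take $w=\operatorname{sign}u'$ near the zeros and make $w/u$ strictly decreasing between them. So an invariant level is convex exactly when the curve beneath it meets $\Gamma$ and is transverse to it.

We record one consequence:
$$\textit{on an invariant convex level, } u \textit{ takes both signs.} \tag{4}$$
For a torus this holds because $u$ has a simple zero. For an annulus it follows from the choice of $\beta_0$.

### 3.2 Finding convex levels

Fix heights $z_1,z_2,\dots\in(-1,1)$ with pairwise disjoint neighbourhoods $J_i$. Let $\mathcal X$ be a space of contact structures that is closed under deformations supported in the interior of the slab. Let $U_i\subset\mathcal X$ be the open set on which $F\times\{z_i\}$ is convex.

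**Lemma 3.1.** *The inclusion $\bigcup_iU_i\subset\mathcal X$ is a homotopy equivalence.*

*The same holds after intersecting with the invariant structures, provided that for each of them every level can be made convex by an equivariant isotopy supported near it.*

*Proof.* Let $(\xi_k)_{k\in D^d}$ be a family in $\mathcal X$ whose boundary lies in $\bigcup U_i$. By compactness, the boundary lies in $U_1\cup\dots\cup U_m$ for some $m$.

For each $k$ and each $j\in\{0,\dots,d\}$, choose an isotopy supported in $\operatorname{int}F\times J_{m+1+j}$ that carries $\xi_k$ into $U_{m+1+j}$. By openness, the same $d+1$ isotopies work for all parameters in a neighbourhood of $k$.

Triangulate $D^d$. For a simplex $\sigma$, let $P_\sigma$ be the closed star of its barycentre in the second barycentric subdivision. These sets cover $D^d$. Those belonging to distinct simplices of the same dimension are disjoint. Take the triangulation so fine that each $P_\sigma$ lies in one of the neighbourhoods above. Let $\phi^\sigma_t$ be the isotopy of that neighbourhood with index $j=\dim\sigma$.

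Choose functions $\chi_\sigma:D^d\to[0,1]$ equal to $1$ on $P_\sigma$, with disjoint supports for distinct simplices of the same dimension. Push $\xi_k$ forward by the composite of the maps $\phi^\sigma_{t\chi_\sigma(k)}$.

For each $k$, the non-trivial factors have disjoint supports, and these miss the first $m$ levels. So this is a homotopy of maps of pairs. At $t=1$, the parameters in $P_\sigma$ lie in $U_{m+1+\dim\sigma}$.

The invariant case is identical, using equivariant isotopies. $\square$

### 3.3 Normalising a convex level

**Lemma 3.2.** *(a) On a torus or annulus, the invariant convex pairs include as a homotopy equivalence into the convex pairs with vertical dividing curves.*

*(b) On a disk, the convex pairs whose dividing set is isotopic to a given system of arcs form a contractible space.*

*Proof.* For fixed $w$, condition (2) is open and convex in $\beta$. As in Lemma 2.3, the map $(\beta,w)\mapsto w^{-1}(0)$ is a homotopy equivalence onto a union of components of the space of multicurves on $F$. The same is true for invariant pairs and invariant multicurves.

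If an invariant $w$ belongs to a convex pair, then averaging $\beta$ gives an invariant pair. By Lemma 2.2, invariant multicurves include into vertical multicurves as a homotopy equivalence. This proves (a). Part (b) follows from Lemma 2.2 and (I1). $\square$

The next lemma is Giroux's realisation lemma [G1] with parameters. We include the proof in order to keep track of the symmetry.

**Lemma 3.3.** *Let $(\xi_k)_{k\in Q}$ be a compact family, with defining forms $\alpha_k$ that equal $\beta_0+w_0\,dz$ near the boundary of a level. Let $(\beta_{k,t},w_{k,t})$, $t\in[0,1]$, be a family of convex pairs such that $\alpha_k$ restricts to $\beta_{k,0}$ on that level.*

*Then there is a deformation $\xi_{k,t}$ of $\xi_k$, supported near the level and away from its boundary, for which the level stays convex. It ends with $\xi_{k,1}=\ker(\beta_{k,1}+w_{k,1}dz)$ near the level.*

*If all the data are invariant over a closed set $Q_0\subset Q$, then so is the deformation.*

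*Proof.* Take the level to be $F=F\times\{0\}$.

*Step 1: making the germ independent of $z$.* A form $\beta_z+v_z\,dz$ is contact along $F$ when
$$v\,d\beta+\beta\wedge(dv-\partial_z\beta)>0\quad\text{at } z=0.$$
This condition is convex among forms with a given restriction to $F$. So the straight path from $\alpha_k$ to $\beta_{k,0}+w_{k,0}dz$ consists of contact forms near $F$.

The Moser vector field of this path vanishes near $\partial F$. Along $F$ it is tangent to the characteristic foliation, because the time derivative of the forms vanishes on $TF$. Cutting it off gives an isotopy that preserves $F$ and its foliation. After applying it, we may assume that $\xi_k=\ker(\beta_{k,0}+w_{k,0}dz)$ on $F\times[-\varepsilon,\varepsilon]$.

*Step 2: following the homotopy.* Put $\eta_{k,t}=\ker(\beta_{k,t}+w_{k,t}dz)$ on $F\times\mathbb R$. The Moser vector field of this family is independent of $z$ and vanishes near the boundary. It gives an isotopy $\psi_{k,t}$ of $F\times\mathbb R$ with $\psi_{k,t}^*\eta_{k,0}=\eta_{k,t}$.

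Let $\chi(z)\geq 0$ equal $1$ near $0$ and be positive exactly on $(-\varepsilon,\varepsilon)$. The contact vector field of $\eta_{k,0}$ with Hamiltonian $\chi w_{k,0}$ has the form $\chi\,\partial_z+\chi'Z_k$. Here $Z_k$ is tangent to the characteristic foliation of $F$, and hence to $\partial F$. Flowing $F$ along this field gives a contact embedding
$$e_k:(F\times\mathbb R,\eta_{k,0})\to(F\times(-\varepsilon,\varepsilon),\xi_k)$$
which is the identity near $F$.

On a thin neighbourhood of $F$, the maps $e_k\circ\psi_{k,t}$ form an isotopy of the inclusion, stationary near $\partial F$. Extend it to an ambient isotopy and pull back $\xi_k$. The result equals $\eta_{k,t}$ near $F$.

In both steps the only choices are cut-off functions, and these can be taken invariant over $Q_0$. $\square$

## 4 Vertical tori and solid tori

This section controls the dividing sets at the first and last stages of the decomposition. The underlying non-parametric statements belong to the classification theory of Giroux and Honda [G3, H1, H2]. We derive them by embedding into $S^2\times S^1$.

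### 4.1 Closing up arcs

**Lemma 4.1.** *(a) Let $P\subset S^2$ be a disk or an annulus, and let $\mu$ be a non-empty multicurve on $P$ consisting of arcs. If $P$ is an annulus, suppose that some arc joins its two boundary circles. Then $\mu$ extends to a single circle in $S^2$.*

*(b) Let $\mu,\mu'$ be non-isotopic systems of arcs on a disk, with the same endpoints. Then there is a system of arcs $\nu$ on the complementary disk such that $\mu\cup\nu$ is connected and $\mu'\cup\nu$ is not.*

*Proof.* We repeatedly join two adjacent endpoints by an arc outside $P$.

(a) On a disk with at least two arcs, some adjacent endpoints lie on different arcs. Join them and continue. Finally, close up the last arc.

On an annulus, fix one boundary circle. While some arc has both ends on it, join an end of such an arc to an adjacent end of a crossing arc. When only crossing arcs end on this circle, join their ends in consecutive pairs. No closed curve has been created, and we are in the case of a disk.

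(b) Take an arc of $\mu'$ with adjacent endpoints. If $\mu$ does not connect these endpoints, join them. This closes up a component of $\mu'$ but none of $\mu$, and (a) completes the construction.

If $\mu$ does connect them, join one of them to its other neighbour. This leaves two non-isotopic systems with one arc fewer, and we conclude by induction. $\square$

### 4.2 The first torus

**Lemma 4.2.** *Let $(Y,\xi)$ be as in Theorem 1.2. There is a simple closed curve $c\subset\Sigma$, missing the cone points, with the following properties.*

*(a) For every $\xi'\in\mathcal C(Y,\xi)$, every convex torus isotopic to $\pi^{-1}(c)$ has vertical dividing curves.*

*(b) The multicurve of every invariant $\xi'\in\mathcal C(Y,\xi)$ meets every curve isotopic to $c$.*

*Proof.* Let $\gamma$ be a component of $\Gamma$. If $\gamma$ does not separate, choose $c$ meeting it once.

If $\gamma$ separates, each side has positive genus or contains at least two cone points. On each side choose an arc that is non-separating or that cuts off a disk with exactly one cone point. Let $c$ be the union of the two arcs.

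In both cases $c$ is a reduced word in the splitting of $\pi_1^{\mathrm{orb}}\Sigma$ along $\gamma$. So in the universal cover, a lift of $c$ crosses some lift of $\gamma$ exactly once.

Let $\widehat\Sigma$ be the open annulus covering $\Sigma$ that corresponds to $c$. The lift $\widehat\Gamma$ contains a component meeting the core once. This component is a line running from one end of $\widehat\Sigma$ to the other. Hence $\widehat\Gamma$ has no essential closed component. It has no contractible one either, since $\Gamma$ is essential.

(a) By Gray stability we may assume $\xi'=\xi$. A convex torus $T$ as in the statement lifts to $\widehat\Sigma\times S^1$. The lift lies in the interior of $A\times S^1$, for some compact annulus $A\subset\widehat\Sigma$ with boundary transverse to $\widehat\Gamma$. By (3), the boundary tori of $A\times S^1$ are convex with vertical dividing curves. By Lemma 4.1(a), (I1) and (I2), the structure on $A\times S^1$ extends to a tight structure on $S^2\times S^1$.

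Suppose the dividing curves of $T$ are not vertical. A tight $T^2\times I$ with convex boundary contains a boundary-parallel convex torus of each rational slope between its boundary slopes [H1, Proposition 4.16]. Apply this on both sides of $T$. The two ranges of slopes are complementary arcs of the circle of slopes, so every rational slope occurs.

In particular, some convex torus has dividing curves parallel to the core of $A$. A Legendrian divide on it bounds a meridian disk in $S^2\times S^1$ and has Thurston–Bennequin invariant zero. This contradicts tightness.

(b) Suppose the multicurve misses such a curve. The characteristic foliation of the torus above it is then non-singular and transverse to the orbits. A small perturbation makes it Morse–Smale. Its closed leaves are transverse to the orbits, and the dividing curves are parallel to them. This contradicts (a). $\square$

### 4.3 Solid tori

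The preimage of a disk with at most one cone point has the form
$$W=\widetilde W/(\mathbb Z/q),\qquad \widetilde W=D^2\times\mathbb R/\mathbb Z .$$
The generator acts by $(x,\theta)\mapsto(\rho x,\theta+1/q)$, where $\rho$ is a rotation of order $q\ge1$. The circle acts by translating $\theta$.

Let $N$ be a positive multiple of $q$. Let $\mathcal C(W)$ be the space of contact structures on $W$ that lift to tight structures on $\widetilde W$ and that equal
$$\ker\big(\cos(N\varphi)\,d\theta-\sin(N\varphi)\,dr\big) \tag{5}$$
near the boundary. A short interval of meridian disks $D^2\times\{\theta\}$ forms a disk slab, with $\theta$ in the role of $z$.

**Proposition 4.1.** *The invariant contact structures in $\mathcal C(W)$ include as a homotopy equivalence.*

*Proof.* *Step 1: the dividing set is an invariant.* For a system of arcs $\mu$ on $D^2$, let $\eta_\mu$ be an invariant structure on $\widetilde W$ with multicurve $\mu$ and germ (5). It exists by (I1), and it is tight by Lemma 4.1(a) and (I2).

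Let $\eta$ be any tight structure on $\widetilde W$ with germ (5). Suppose it has a convex meridian level with dividing set $\mu$. By Giroux's criterion, $\mu$ consists of arcs. By Lemmas 3.2(b) and 3.3, we can deform $\eta$ to agree with $\eta_\mu$ near that level. The rest of $\widetilde W$ is a ball. So Theorem 2.1 shows that $\eta$ is isotopic to $\eta_\mu$ relative to the boundary.

If $\mu$ and $\mu'$ are not isotopic, then neither are $\eta_\mu$ and $\eta_{\mu'}$. Indeed, glue in an invariant structure with the multicurve $\nu$ of Lemma 4.1(b). By (I2), one result is tight and the other is overtwisted.

Thus all convex meridian levels, for all structures isotopic to $\eta$, have the same dividing set up to isotopy.

*Step 2: the invariant structures.* By Step 1, $\mathcal C(W)$ splits into unions of components $\mathcal C_\mu$, indexed by the dividing set. A convex level in $W$ lifts to $q$ levels in $\widetilde W$, whose dividing sets differ by powers of $\rho$. So if $\mathcal C_\mu$ is non-empty, the isotopy class of $\mu$ is $\rho$-invariant.

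Drawing the arcs as straight chords, adjusted near the boundary, gives a $\rho$-invariant representative. For $q>1$ it misses the centre, since $\rho$ preserves the signs. Choose a $\rho$-invariant defining function $u$, apply (I1), and average $\lambda$ in (1) over $\mathbb Z/q$. This gives an invariant structure $\xi_\mu\in\mathcal C_\mu$.

For an invariant structure, every meridian level is convex, and its dividing set is the lifted multicurve. A system of arcs in the orbifold $D^2/\rho$ is determined up to isotopy by the isotopy class of its lift. By Lemmas 2.2 and 2.3, the invariant structures in $\mathcal C_\mu$ therefore form a contractible space.

*Step 3: $\mathcal C_\mu$ is contractible.* Form the open sets $U_i\subset\mathcal C_\mu$ of §3.2 for a slab of meridian disks. Each of them contains $\xi_\mu$.

Consider a sphere of contact structures in a finite intersection $U_I$. By Lemmas 3.2(b) and 3.3, we can deform it within $U_I$ until every member agrees with $\xi_\mu$ near the levels in $I$. The members then differ from $\xi_\mu$ only inside finitely many disjoint balls, which we may take to have convex boundary. Theorem 2.1 contracts the family to $\xi_\mu$.

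So $U_I$ is contractible. Lemma 2.1 with $A=\{\xi_\mu\}$ shows that $\bigcup U_i$ is contractible. By Lemma 3.1, so is $\mathcal C_\mu$. $\square$

## 5 Making families of contact structures invariant

We now prove Theorem 1.2. Fix $(Y,\xi)$ as in its statement.

### 5.1 Cutting along a torus or an annulus

Let $K\subset\Sigma$ be a compact piecewise smooth subpolyhedron missing the cone points. Let $\zeta$ be the germ of an invariant contact structure along $\pi^{-1}(K)$.

Write $\mathcal C(K,\zeta)$ for the space of structures in $\mathcal C(Y,\xi)$ with germ $\zeta$. Write $\mathcal S(K,\zeta)$ for its subspace of invariant structures. Call $(K,\zeta)$ *good* if $\mathcal S(K,\zeta)\to\mathcal C(K,\zeta)$ is a homotopy equivalence. Both spaces are allowed to be empty. Our goal is to show that $K=\emptyset$ is good.

We use slabs $\pi^{-1}(R)$ of two kinds.

* $K=\emptyset$, and the slab is a torus slab over a collar $R$ of the curve $c$ of Lemma 4.2.
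* The slab is an annulus slab over a rectangle $R=[0,1]\times[-1,1]$. The rectangle meets $K$ exactly in $\{0,1\}\times[-1,1]$, and there $\zeta$ has the form required in §3.1.

For a finite non-empty set $I$ of indices, let $K_I$ be the union of $K$ with the curves in $R$ beneath the levels $z_i$, $i\in I$.

**Proposition 5.1.** *Suppose that $(K_I,\zeta')$ is good for every $I$ and every invariant germ $\zeta'$ that extends $\zeta$ and makes the levels in $I$ convex. Then $(K,\zeta)$ is good.*

*Proof.* Put $\mathcal X=\mathcal C(K,\zeta)$ and $\mathcal S=\mathcal S(K,\zeta)$.

Every convex level of a structure in $\mathcal X$ has vertical dividing curves. For the torus this is Lemma 4.2(a). For the annulus, the dividing curves are closed because $w=1$ near the boundary, and they are essential by Giroux's criterion.

For a structure in $\mathcal S$, a small equivariant isotopy makes the curve beneath a given level transverse to the multicurve. The two curves meet: by Lemma 4.2(b) for the torus, and by the boundary condition for the annulus. So the level becomes convex, and both parts of Lemma 3.1 apply.

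By Lemmas 3.1 and 2.1, it suffices to prove that each inclusion $\mathcal S\cap U_I\to U_I$ is a homotopy equivalence. Take a map
$$(D^d,\partial D^d)\to(U_I,\mathcal S\cap U_I).$$
Choose defining forms on the slab, and convex pairs on the levels in $I$, continuously in the parameter and invariantly over $\partial D^d$. This is possible by averaging and partitions of unity.

By Lemma 3.2(a), the family of convex pairs on each level is homotopic to a constant invariant pair, through families that are invariant over $\partial D^d$. Lemma 3.3 realises these homotopies by a homotopy of our map of pairs.

After this homotopy, all members of the family have the same invariant germ $\zeta'$ along $\pi^{-1}(K_I)$. So the map takes values in the pair $(\mathcal C(K_I,\zeta'),\mathcal S(K_I,\zeta'))$. By hypothesis it can be deformed, within this pair, into $\mathcal S(K_I,\zeta')$. Since $\mathcal C(K_I,\zeta')\subset U_I$, this finishes the proof. $\square$

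### 5.2 The induction

Call $(K,\zeta)$ *marked* if $K\ne\emptyset$ and the function $u$ of $\zeta$ takes both signs on each boundary circle of every sufficiently thin regular neighbourhood of $K$.

**Proposition 5.2.** *Every marked pair is good.*

*Proof.* Let $\kappa$ be the least number of disjoint arcs needed to cut the exterior of $K$ into disks with at most one cone point each. We argue by induction on $\kappa$.

Take a map $(D^d,\partial D^d)\to(\mathcal C(K,\zeta),\mathcal S(K,\zeta))$. Its members all agree with $\zeta$ over a common neighbourhood $O$ of $K$. Choose a thin regular neighbourhood $K'\subset O$ of $K$, with smooth boundary transverse to the multicurve $\Gamma_\zeta$ of $\zeta$. Since the pair is marked, each circle of $\partial K'$ meets $\Gamma_\zeta$.

*The case $\kappa=0$.* The complement of $\pi^{-1}(\operatorname{int}K')$ is a union of solid tori $W$ as in §4.3. Each boundary torus is invariant and convex.

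Choose $N$ so that the germ (5) has the same number of dividing curves on $\partial W$ as $\zeta$ does. The two invariant convex pairs on $\partial W$ are then homotopic, by the proof of Lemma 3.2. Lemma 3.3 gives an invariant deformation of $\zeta$, supported over $O$, after which the germ along $\partial W$ is (5). Apply this same deformation to every member of the family.

Each member is universally tight, and $W$ is $\pi_1$-injective in $Y$. So its lift to the universal cover of $W$ is tight, and hence so is its lift to $\widetilde W$. The restrictions to $W$ therefore lie in $\mathcal C(W)$.

Proposition 4.1 deforms the family on each $W$ to an invariant one, keeping it invariant over $\partial D^d$. Outside the solid tori it is invariant already.

*The case $\kappa>0$.* Let $a$ be one arc of a minimal cutting system for the exterior of $K'$. To each circle of $\partial K'$ attach a *whisker*: a short arc of $\Gamma_\zeta$ that leaves $K'$ and stays in $O$. Let $K''$ be the union of $K'$ and the whiskers. Our family lies in $\mathcal C(K'',\zeta)$, so it suffices to show that $(K'',\zeta)$ is good.

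The function $u$ is positive on one side of a whisker and negative on the other. Slide the ends of $a$ to two distinct interior points of whiskers. Arrange that $a$ starts on a positive side and ends on a negative side.

Trivialise the circle bundle near $a$, and write $\zeta=\ker(\lambda+u\,d\theta)$ near its ends. By (1), $\lambda$ does not vanish on the tangent line of $\Gamma_\zeta$. So locally $\lambda=h\,dz$ with $h>0$, and
$$\zeta=\ker\big((u/h)\,d\theta+dz\big).$$
Put $s=u/h$ near the initial point and $s=1+u/h$ near the final point.

Both charts $(s,\theta,z)$ are positively oriented in $Y$. After rescaling $z$ and $h$, the charts $(s,z)$ therefore extend to coordinates on a thin rectangle $R$ along $a$. This gives an annulus slab for $(K'',\zeta)$ as in §5.1.

Consider a pair $(K''_I,\zeta')$ as in Proposition 5.1. Its exterior is obtained by cutting along parallel copies of $a$, so it has smaller $\kappa$. It is also marked. Indeed, each boundary circle is either unchanged or runs along a copy of $a$, and on that copy $u$ takes both signs by (4).

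By induction $(K''_I,\zeta')$ is good. Proposition 5.1 shows that $(K'',\zeta)$ is good. $\square$

### 5.3 Proof of Theorem 1.2

Apply Proposition 5.1 with $K=\emptyset$. Each $K_I$ consists of parallel copies of $c$, and each pair $(K_I,\zeta')$ is marked by (4). These pairs are good by Proposition 5.2. Hence the invariant structures include into $\mathcal C(Y,\xi)$ as a homotopy equivalence.

In particular they form a connected space, namely the component of $\xi$ among all invariant contact structures. Lemmas 2.3 and 2.2 identify its homotopy type. $\square$

## 6 Contactomorphism groups

We pass from contact structures to contactomorphisms by means of the Gray fibration [GM]
$$\mathrm{Cont}_0(Y,\xi)\longrightarrow\mathrm{Diff}_0(Y)\longrightarrow\mathcal C(Y,\xi). \tag{6}$$
For a closed Haken manifold, $\mathrm{Diff}_0(Y)$ is aspherical, and evaluation at a point identifies its fundamental group with the centre of $\pi_1Y$ [Ha1, Ha2, I].

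For $T^3$, this says that the translations include into $\mathrm{Diff}_0(T^3)$ as a homotopy equivalence. For every other $Y$ in Theorem 1.2, the centre is generated by a regular orbit. So the action $S^1\to\mathrm{Diff}_0(Y)$ is a homotopy equivalence.

### 6.1 Proof of Theorem 1.1

Let the circle act on $T^3$ by translating $\theta$. For $\xi_n$ we have $u=\cos(2\pi nx)$. So $\Gamma$ consists of $2n$ equally spaced parallel circles in $T^2$.

The translates of $\xi_n$ correspond bijectively to the translates of the signed multicurve $\Gamma$. Part (A) now follows from Theorem 1.2 and Lemmas 2.2 and 2.3.

For (B), map the fibration $T^2\times\mathbb Z/n\to T^3\to S^1$ into (6). The maps on total spaces and on bases are homotopy equivalences. Hence so is the map on fibres. $\square$

### 6.2 Proof of Corollary 1.1

In case (A) the base of (6) is contractible. So $\mathrm{Cont}_0(Y,\xi)\to\mathrm{Diff}_0(Y)$ is a homotopy equivalence, and therefore so is $S^1\to\mathrm{Cont}_0(Y,\xi)$.

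In case (B) the base is a circle. The map $\mathrm{Diff}_0(Y)\to\mathcal C(Y,\xi)$ is null-homotopic, since the circle action fixes $\xi$. The fibre is thus equivalent to $S^1\times\Omega S^1\simeq S^1\times\mathbb Z$. $\square$

### 6.3 Proof of Corollary 1.2

Write $(Y_\#,\xi_\#)$ for the connected sum along Darboux balls $B_\pm$. Let $\mathcal F_\pm\subset\mathcal C(Y_\pm,\xi_\pm)$ be the subspace of structures equal to $\xi_\pm$ on $B_\pm$.

Evaluation at the centre of $B_\pm$ gives a fibration sequence $\mathcal F_\pm\to\mathcal C(Y_\pm,\xi_\pm)\to S^2$. Let $\mathcal O_\pm\in\pi_1\mathcal F_\pm$ be the image of the generator of $\pi_2S^2$. The total space is contractible by Theorem 1.2. So $\pi_1\mathcal F_\pm$ is infinite cyclic, generated by $\mathcal O_\pm$.

We use three results of [FME].

* There is a fibration sequence $\mathcal F_-\times\mathcal F_+\to\mathcal C(Y_\#,\xi_\#)\to S^2$. Its connecting map sends the generator of $\pi_2S^2$ to $(\mathcal O_-,\mathcal O_+)$ (Theorem 1.3 and Proposition 3.2).
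* The connecting map of (6) sends $(\mathcal O_-,0)$ to $\tau^2$ (Proposition 3.1).
* If both summands are aspherical, then $\pi_1\mathrm{Diff}(Y_\#)=0$ (Lemma 6.1).

By the first, $\pi_1\mathcal C(Y_\#,\xi_\#)\cong\mathbb Z^2/\langle(1,1)\rangle$ is infinite cyclic, generated by $(\mathcal O_-,0)$. By the third, the connecting map of (6) carries this group isomorphically onto $\pi_0\mathrm{Cont}_0(Y_\#,\xi_\#)$. By the second, the generator goes to $\tau^2$. $\square$
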